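# Saturated lattice sphere packings exist in all large dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$ and all large $n$ there is a lattice in $\mathbb R^n$ with packing density at least $c_\varepsilon n^2 2^{-n}$ and covering density at most $(\frac12+\varepsilon)n\log n$. Its covering radius is smaller than its minimal distance. This disproves the conjecture that no lattice sphere packing in high dimensions is saturated, and it takes Butler's 1972 packing-covering bound $2+o(1)$ below $2$. The same packing has no free plane of dimension $Cn/\log n$, so Henk's lower bound for free planes has the correct order. We also prove the covering bound for Haar-random lattices.

## 1. Introduction

Let $B$ be the closed Euclidean unit ball in $\mathbb R^n$ and $\kappa_n$ its volume. A lattice $\Lambda$ with minimal distance $\lambda(\Lambda)$ and covering radius $\mu(\Lambda)$ has packing and covering densities
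$$\Delta(\Lambda)=\frac{\kappa_n(\lambda(\Lambda)/2)^n}{\det\Lambda},\qquad \Theta(\Lambda)=\frac{\kappa_n\mu(\Lambda)^n}{\det\Lambda}.$$

How much empty space must a lattice packing leave? Henk [He] and Zong [Zo] discuss two ways to measure it.

The first is the packing-covering constant $\gamma_n=\inf_\Lambda 2\mu(\Lambda)/\lambda(\Lambda)$. A packing is *saturated* if no further ball can be added. For a lattice this means $\mu<\lambda$. If $\gamma_n\ge2$, then no lattice packing is saturated, and some non-lattice packing is at least twice as dense as every lattice packing.

The second concerns *free planes*, that is, affine subspaces missing the interiors of all the balls. Let $\mathrm{fp}(n)$ be the largest $k$ such that every lattice sphere packing in $\mathbb R^n$ has a free plane of dimension $k$.

### Previous results

*Packing-covering.* Rogers [Ro1] proved $\gamma_n\le3$, and Butler [Bu] proved $\gamma_n\le2+o(1)$. It has been conjectured that $\gamma_n\ge2$ for large $n$. Cohn [Co, Lecture 1, §4] writes: "It's natural to guess that when $n$ is large enough, no lattice packing in $\mathbb R^n$ is ever saturated, but this conjecture remains out of reach."

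*Packing.* Klartag [Kl] found lattices with $\Delta\ge cn^22^{-n}$. A further unbounded factor was gained in a sparse set of dimensions in [AGZ], and in all large dimensions in [GGS].

*Covering.* Every lattice has $\Theta\ge cn$ [CFR]. After work of Rogers [Ro3], Gao, Liu, Pikhurko and Sun [GLPS], and Li and Liu [LL], the best upper bound for lattices is $Cn\log n$ [OA]. For non-lattice coverings, Dumer [Du] obtained $(\frac12+o(1))n\log n$; see also [BGLPS]. For Haar-random lattices, Ordentlich, Regev and Weiss [ORW1] obtained $\Theta\le n^{2+o(1)}$ with high probability.

*Free planes.* Henk [He] proved $\mathrm{fp}(n)\ge n/\log_2n$ for large $n$. Henk, Ziegler and Zong [HZZ] proved $\mathrm{fp}(n)\le cn$ with $c<1$.

### New results

**Theorem 1.** There is an absolute constant $C$, and for every $\varepsilon>0$ a constant $c_\varepsilon>0$, such that for all sufficiently large $n$ some lattice $\Lambda\subset\mathbb R^n$ has the following three properties.

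- (a) $\Delta(\Lambda)\ge c_\varepsilon n^22^{-n}$.
- (b) $\Theta(\Lambda)\le(\frac12+\varepsilon)n\log n$.
- (c) The packing $\Lambda+\frac12\lambda(\Lambda)B$ has no free plane of dimension at least $Cn/\log n$.

Since $(2\mu/\lambda)^n=\Theta/\Delta$, Theorem 1 and Henk's lower bound give the following.

**Corollary 2.** For all large $n$,
$$\gamma_n\le 2\Big(\frac{C\log n}{n}\Big)^{1/n}=2-(2-o(1))\frac{\log n}{n}.$$
In particular, saturated lattice sphere packings exist in all large dimensions. Moreover, $\mathrm{fp}(n)$ is of order $n/\log n$.

By [CFR], replacing the coefficient $2-o(1)$ by a constant larger than $2$ would improve the exponent of $n$ in Klartag's packing bound.

Part (b) by itself shows that lattices attain the best density known for arbitrary sphere coverings. In fact most lattices do.

**Theorem 3.** For every $\varepsilon>0$, a Haar-random lattice $L\subset\mathbb R^n$ satisfies $\Theta(L)\le(\frac12+\varepsilon)n\log n$ with probability tending to $1$.

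### Method

We start from a random lattice and let the quadratic form perform a diffusion. This idea is Klartag's [Kl]. We replace his hard contact constraints by a barrier that slows the diffusion, in the spirit of the Dikin walk [KN].

The main new point is that the diffusion also produces a thin covering. We show that the lattice points near any centre in a fine net lie in pseudorandom directions, both relative to each other and relative to the short lattice vectors. Their distances to the centre therefore move almost independently and hardly feel the barrier. The probability of leaving the centre uncovered then obeys essentially the Poisson bound, and a union bound finishes the proof. As in [Du, BGLPS], the constant $\frac12$ comes from a net of mesh about $n^{-1/2}$.

## 2. Notation and tools

Throughout, $n$ is large and $\ell=\log n$. The letters $c,C$ denote positive absolute constants. For $y\ne0$ put $\hat y=y/|y|$. Let $L$ be a Haar-random lattice of determinant $\kappa_n$.

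**Mean values** (Siegel and Rogers, see [Ro2]). For $k<n$ and measurable $\varphi\ge0$,
$$\mathbb E\sum_{\substack{v_1,\dots,v_k\in L\\ \text{linearly independent}}}\varphi(v_1,\dots,v_k)=\kappa_n^{-k}\int\varphi. \tag{1}$$

**Smooth coverings** ([ORW2, Theorem 1.2], with both parameters equal to $1/\ell$). With probability $1-o(1)$,
$$\big|\,\#(L\cap(z+V^{1/n}B))-V\,\big|\le V/\ell\qquad\text{for all }z\in\mathbb R^n,\ V\ge n^4. \tag{2}$$

**The sphere.** Let $u$ be uniform on $S^{n-1}$, let $v$ be a unit vector, and let $\Phi$ be an $a$-Lipschitz function on $S^{n-1}$ with mean zero. Then
$$\mathbb P(|\langle u,v\rangle|\ge t)\le2e^{-nt^2/2},\qquad \mathbb P(|\Phi(u)|\ge t)\le2e^{-cnt^2/a^2}. \tag{3}$$
Also $\mathbb E\,n\langle u,v\rangle^2=1$ and $\mathbb E\,n^2\langle u,v\rangle^4\le3$.

**The Welch bound.** Let $u_1,\dots,u_k$ be unit vectors with $\langle u_i,u_j\rangle^2\le t$ for $i\ne j$. Let $P_F$ be the orthogonal projection onto a subspace $F$. Cauchy–Schwarz for the trace inner product gives
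$$\sum_i|P_Fu_i|^2=\Big\langle P_F,\sum_iu_iu_i^{\mathsf T}\Big\rangle\le\sqrt{(k+k^2t)\dim F}. \tag{4}$$
In particular, if all $u_i$ lie in $F$ and $t\dim F\le\frac12$, then $k\le2\dim F$.

## 3. Local structure of a random lattice

Put
$$K=320,\qquad R=n^{K/n},\qquad \tau=\ell^3/n,\qquad \omega=n^{-1/2}\ell^{-4}.$$
Let $X$ contain one vector from each pair $\pm x$ of nonzero points of $L\cap RB$. For $z\in\mathbb R^n$ let $Y_z=(L-z)\cap RB$.

Fix a maximal $\omega$-separated set $Z\subset2B$, independent of $L$. A ball of radius $r\ge\omega$ contains at most $(3r/\omega)^n$ points of $Z$. Call $z\in Z$ *relevant* if $\operatorname{dist}(z,L)\ge\frac12$. Put $\nu_z=2$ if $\operatorname{dist}(2z,L)<n^{-1/3}$, and $\nu_z=1$ otherwise.

If $\lambda(L)\ge\frac12$, then $\frac12L\cap3B$ has at most $C^n$ points, and therefore
$$\#Z\le e^{(1/2+o(1))n\ell},\qquad \#\{z\in Z:\nu_z=2\}\le e^{(1/6+o(1))n\ell}. \tag{5}$$

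Let $J$ be the set of integers in $[n^{10},n^{12}]$.

**Proposition 4.** With probability $1-o(1)$, the lattice $L$ is *good* in the following sense. We have $\lambda(L)^n\ge1/n$, $\mu(L)\le2$ and $\#X\le n^K$. For every relevant $z\in Z$ there are vectors $y_j\in L-z$ $(j\in J)$, with directions $u_j=\hat y_j$, such that:

(i) $1\le|y_j|^n\le(1+3/\ell)\nu_z\,j$.

(ii) For every unit vector $v$, fewer than $n$ indices satisfy $|\langle u_j,v\rangle|\ge\ell^3/\sqrt n$.

(iii) For all $a\in[-1,1]^J$,
$$\Big|\sum_{j\ne k}a_ja_k\big(\langle u_j,u_k\rangle^2-\tfrac1n\big)\Big|\le4n^{-13/12}(\|a\|_1+n)^2.$$

(iv) For all $a\in[0,1]^J$ and $w\in[0,n^{1/10}]^X$,
$$\sum_{j,x}a_jw_x\big(\langle u_j,\hat x\rangle^2-\tfrac1n\big)^2\le5n^{-2}(\|a\|_1+n)(\|w\|_1+n).$$

**Proof.** Call a set of nonzero vectors *nearly orthogonal* if distinct members satisfy $\langle\hat p,\hat p'\rangle^2\le\tau$.

We may assume (2). Then $\mu(L)\le2$, $\#X\le n^K$, and every unit ball contains at most $2n^4$ lattice points. By (1) we may assume $\lambda(L)^n\ge1/n$. Then $R<2\lambda(L)$, so no two members of $X$ are parallel. By (1) and (3), we may assume that $X$ is nearly orthogonal, at a cost of $2n^{2K}e^{-\ell^3/2}$ in probability.

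For relevant $z$, define the *lift* of $y\in Y_z$ to be the lattice point $y+z$, and the lift of $x\in X$ to be $x$. We bound expected numbers of tuples with linearly independent lifts by (1). In that formula each vector contributes mass $R^n=n^K$, and the directions are independent and uniform.

*Step 1: selecting a nearly orthogonal subset.* A *bad pair* is a pair $(y,p)$ with $y\in Y_z$, $p\in(Y_z\cup X)\setminus\{y\}$ and $\langle\hat y,\hat p\rangle^2>\tau$. Let $m_1=\lceil n\ell^{-3/2}\rceil$. For fixed $z$, the expected number of $m_1$-tuples of bad pairs whose $2m_1$ lifts are linearly independent is at most
$$(4n^{2K}e^{-\ell^3/2})^{m_1}\le e^{-3n\ell}.$$
By (5), we may assume that no relevant $z$ has such a tuple.

Fix a relevant $z$. Take a maximal family of bad pairs with independent lifts, and let $F$ be the span of these lifts and $z$. Then $\dim F\le2m_1$. By maximality, the two vectors of every bad pair are linearly dependent modulo $F$.

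Define $\alpha>0$ by $\alpha^2=R^2-1=O(\ell/n)$. If $v$ is a unit vector, $|y|\le R$ and $\langle y,v\rangle\ge\alpha$, then $|y-\alpha v|\le1$. Hence, for $Y=Y_z$ and for $Y=X$,
$$\#\{y\in Y:\ |y|\ge1,\ |\langle\hat y,v\rangle|\ge\alpha\}\le4n^4. \tag{6}$$

Call $p\in Y_z\cup X$ *exceptional* if $|p|<1$ or $|P_F\hat p|\ge1/20$. There are $O(n^5)$ exceptional vectors. Indeed, at most $4n^4$ have norm below $1$. If $Y_z$ or $X$ contained $4n^5$ others, then by (6) we could greedily choose $n$ of them with pairwise $|\langle\hat p,\hat p'\rangle|<\alpha$. Then (4) would give the contradiction
$$n/400\le\sqrt{2m_1(n+n^2\alpha^2)}=O(n\ell^{-1/4}).$$

Delete from $Y_z$ all exceptional vectors, and all $y$ with $|\langle\hat y,\hat p\rangle|\ge\alpha$ for some exceptional $p$. By (6) this deletes $O(n^9)$ vectors.

Suppose that $y$ survives and $(y,p)$ is bad. Since $\tau>\alpha^2$, the vector $p$ is not exceptional. The projections of $\hat y$ and $\hat p$ to $F^\perp$ are parallel, with lengths in $[1-\frac1{400},1]$. Their projections to $F$ have length below $\frac1{20}$. As $1\le|y|,|p|\le R$, either $|y-p|\le\frac15$ or $|y+p|\le\frac15$.

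Since $\operatorname{dist}(z,L)\ge\frac12$, this rules out $p\in X$. For $p\in Y_z$, the bound $\lambda(L)>\frac12$ rules out $|y-p|\le\frac15$. Thus $y+p=v_z$, where $v_z$ is the unique point of $L-2z$ of norm at most $\frac15$. If there is no such point, no further deletion is needed. Otherwise we proceed as follows.

- If $\nu_z=1$, then $|v_z|\ge n^{-1/3}$, so $|y-v_z/2|^2\le R^2-|v_z|^2/4\le1$. There are at most $2n^4$ such $y$, and we delete them.
- If $\nu_z=2$, we delete the longer vector from each pair $\{y,v_z-y\}$ of distinct survivors, breaking ties arbitrarily.

Let $Y'_z$ be the remaining set. Then $Y'_z\cup X$ is nearly orthogonal. For $n^4\le V\le n^K$, at least $((1-1/\ell)V-O(n^9))/\nu_z$ members of $Y'_z$ satisfy $|y|^n\le V$. Taking $y_j$ to be the $j$-th shortest member gives (i).

*Step 2: proof of (ii).* Take an $n^{-1/2}$-net of $S^{n-1}$ of size at most $e^{n\ell}$, and put $m_2=\lceil n\ell^{-4}\rceil$. Fix $z$ and a net point $v'$. Consider $m_2$-tuples in $Y_z$ with independent lifts, all of whose members satisfy $|\langle\hat y,v'\rangle|\ge\ell^3/(2\sqrt n)$. Their expected number is at most
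$$(2n^Ke^{-\ell^6/8})^{m_2}\le e^{-3n\ell}.$$
So we may assume that there are none, for any $z$ and $v'$. The vectors counted in (ii) then span a space of dimension at most $m_2$. Since $m_2\tau\le\frac12$, there are at most $2m_2<n$ of them by (4).

*Step 3: proof of (iii) and (iv).* For $r\in\{1,2\}$ and unit vectors $u,v$, let
$$\psi_r(u,v)=\min(n\langle u,v\rangle^2,\ell^3)^r-E_r,$$
where the constant $E_r$ makes the mean over $v$ zero. Then $|\psi_r|\le\ell^6$, $E_1=1-O(1/n)$ and $E_2\le3$. Fix $r$, and for a finite set $P$ put $\Phi_P(v)=\sum_{p\in P}\psi_r(\hat p,v)$.

Let $k_0=\lceil n^{1/3}\rceil$, and suppose that $P$ is nearly orthogonal with $\#P\le k_0$. Since $k_0\sqrt\tau=o(1)$, the Gram matrix of its directions has eigenvalues in $[\frac12,2]$. The function $t\mapsto\min(t^2,\ell^3)^r$ is $\ell^5$-Lipschitz, so $\Phi_P$ is $\ell^5\sqrt{2nk_0}$-Lipschitz. By (3), for uniform $v$,
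$$\mathbb P(|\Phi_P(v)|>n^{1/4})\le2\exp(-cn^{1/6}\ell^{-10})\le\exp(-n^{1/7}).$$

Put $m_3=\lceil n^{9/10}\rceil$. Consider configurations consisting of such a set $P$, contained in $Y_z$ or in $X$, and $m_3$ vectors $y\in Y_z$ with $|\Phi_P(\hat y)|>n^{1/4}$, all lifts being jointly independent. Their expected number is at most
$$2k_0\,n^{K(k_0+m_3)}\exp(-m_3n^{1/7})\le e^{-3n\ell},$$
because $\frac9{10}+\frac17>1$. We may assume that there are none, for any $z$ and $r$.

Now let $P\subset Y'_z$ or $P\subset X$, with $\#P\le k_0$. The set $P$ is linearly independent, so its lifts become independent after we drop at most one member. Dropping it changes $\Phi_P$ by at most $\ell^6$. Hence the vectors $y\in Y'_z$ with $|\Phi_P(\hat y)|>2n^{1/4}$ span a space of dimension at most $k_0+m_3$. By (4) there are at most $3n^{9/10}$ of them. For $a\in[-1,1]^J$ it follows that
$$\sum_j|a_j\Phi_P(u_j)|\le2n^{1/4}\|a\|_1+3n^{9/10}k_0\ell^6\le3k_0n^{-1/12}(\|a\|_1+n).$$

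An arbitrary subset $P$ of $Y'_z$ or of $X$ splits into at most $\#P/k_0+1$ sets of size at most $k_0$. Let $w$ be a real weight on $Y'_z$ or on $X$ with $\|w\|_\infty\le n^{1/10}$. Integrate the last bound over the level sets of the positive and negative parts of $w$. Since $\|w\|_1/k_0+2\|w\|_\infty\le(\|w\|_1+n)/k_0$, we obtain
$$\Big|\sum_{j,p}a_jw_p\psi_r(\hat p,u_j)\Big|\le3n^{-1/12}(\|a\|_1+n)(\|w\|_1+n). \tag{7}$$

For (iii), take $r=1$ and $w=a$. By near orthogonality, $n\langle u_j,u_k\rangle^2-1=\psi_1(u_j,u_k)+O(1/n)$ for $j\ne k$. The diagonal terms in (7) total at most $\ell^3\|a\|_1$. This gives (iii).

For (iv), take $r=2$ and use $(n\langle u_j,\hat x\rangle^2-1)^2\le\psi_2(\hat x,u_j)+4$, which again holds by near orthogonality. ∎

## 4. The diffusion and the packing

Let $\mathcal S$ be the space of symmetric $n\times n$ matrices of trace zero, with the trace inner product and its norm $|\cdot|$. Its dimension is $d=n(n+1)/2-1$. For $y\neq0$ put $U_y=\hat y\hat y^{\mathsf T}-I/n\in\mathcal S$. For $H\in\mathcal S$,
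$$\langle U_x,U_y\rangle=\langle\hat x,\hat y\rangle^2-\tfrac1n,\qquad \big\langle(I+\tfrac2nH)y,y\big\rangle=|y|^2\big(1+\tfrac2n\langle H,U_y\rangle\big). \tag{8}$$

Fix $\delta\in(0,1]$, to be chosen later independently of $n$. Put
$$T=20\ell,\qquad \rho^n=\delta n^2e^{-T/2},\qquad b_x(H)=\frac n2\Big(1-\frac{\rho^2}{|x|^2}\Big)+\langle H,U_x\rangle.$$
By (8), $b_x(H)>0$ if and only if $\langle(I+\frac2nH)x,x\rangle>\rho^2$.

Let $\beta=n^{-1/100}$, $D=100(K+6)$ and $\Gamma=2D(D+1)$. Define
$$w(b)=\begin{cases}\Gamma/\max(b,\beta)^2,& b\le1,\\ \Gamma\max(2-b,0),& b\ge1.\end{cases}$$
This function is Lipschitz and $0\le w\le n^{1/10}$. Define operators on $\mathcal S$ by
$$G(H)=\sum_{x\in X}w(b_x(H))\,U_x\otimes U_x,\qquad \Sigma(H)=(\mathrm{Id}+G(H))^{-1}.$$
Inversion reverses the order of positive operators, and $|U_x|\le1$. Therefore
$$\mathrm{Id}-G\preceq\Sigma\preceq\mathrm{Id},\qquad \langle\Sigma U_x,U_x\rangle\le\frac1{1+w(b_x)}\quad(x\in X). \tag{9}$$

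Let $W_t$ be a standard Brownian motion in $\mathcal S$, independent of $L$. Given $L$, solve
$$dH_t=\Sigma(H_t)^{1/2}\,dW_t,\qquad H_0=0.$$
The coefficient is bounded and Lipschitz, so there is a unique strong solution. Write
$$S_t=\sum_{x\in X}w(b_x(H_t)),\qquad A=I+\tfrac2nH_T.$$
We also consider the *free process*, in which $w$ is replaced by $0$. There $H_t=W_t$ and $S_t=0$.

In both cases $\langle H_t,U_y\rangle$ is a continuous martingale whose quadratic variation grows at rate at most $1$. So, given $L$,
$$\mathbb P(\pm\langle H_T,U_y\rangle\ge s)\le e^{-s^2/(2T)}\qquad(s\ge0). \tag{10}$$

**Lemma 5.** For either process, with probability $1-o(1)$ uniformly in $L$, we have $\|A-I\|_{\rm op}\le\frac12$ and
$$-T-o(1)\le\log\det A\le-T+\frac2{n^2}\int_0^TS_t\,dt+o(1).$$

**Proof.** Apply (10) on a $\frac14$-net of the sphere with at most $9^n$ points. This gives $\|H_T\|_{\rm op}\le C\sqrt{nT}$ with probability $1-o(1)$.

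By Itô's formula, $|H_T|^2-\int_0^T\operatorname{tr}\Sigma\,dt$ has mean zero and variance at most $4\int_0^T\mathbb E|H_t|^2dt\le2dT^2$. So its absolute value is at most $n^{3/2}$ with probability $1-o(1)$. By (9), $d-S_t\le\operatorname{tr}\Sigma\le d$.

On these events, $\operatorname{tr}H_T=0$ and Taylor expansion give
$$\log\det A=-2|H_T|^2/n^2+O(\ell^{3/2}n^{-1/2}).$$
Finally, $2dT/n^2=T+o(1)$. ∎

**Lemma 6.** There is an absolute constant $C_0\ge1$ such that, with probability at least $\frac34-o(1)$ over $L$ and $W$, the lattice $L$ is good,
$$\int_0^TS_t\,dt\le C_0\delta n^2,\qquad\text{and}\qquad \langle Ax,x\rangle>\rho^2\ \text{ for all }x\in L\setminus\{0\}.$$

**Proof.** All probabilities and expectations in this proof are restricted to the event that $L$ is good. Let $g_t$ denote a centred Gaussian variable of variance $t$.

For $x\in X$ put $\sigma_x=n\log(|x|/\rho)$. Then $7\ell\le\sigma_x=O(\ell)$, so $b_x(0)\ge\sigma_x-\sigma_x^2/n\ge\sigma_x-1$. Let $t_x$ be the first time that $b_x(H_t)=2$. A time change and the reflection principle give $\mathbb P(t_x\le t\mid L)\le2\,\mathbb P(g_t\ge\sigma_x-3)$. By (1),
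$$\mathbb E\,\#\{x\in X:t_x\le t\}\le2\rho^n\int_{\mathbb R}e^\sigma\,\mathbb P(g_t\ge\sigma-3)\,d\sigma=2e^3\rho^ne^{t/2}. \tag{11}$$

Let $\theta$ be the minimum of $T$ and the first time that $b_x(H_t)=\beta$ for some $x\in X$. Put $\chi(b)=b^{-D}+\Gamma$, so that $\chi''(b)=\frac12\Gamma b^{-D-2}$. Checking $b\le1$ and $b\ge1$ separately, we find
$$\frac{\chi''(b)}{2(1+w(b))}\le\frac{\chi(b)}4,\qquad w(b)\le\Gamma\chi(b)\qquad(b\ge\beta).$$
By (9) and Itô's formula, the process $e^{-(t-t_x)/4}\chi(b_x(H_t))$, started at $t_x$ and stopped at $\theta$, is a supermartingale. Its initial value is $\chi(2)$. This has two consequences.

First,
$$\mathbb P(b_x(H_\theta)=\beta\mid L)\le\chi(2)e^{T/4}\beta^D=O(n^{-K-1}).$$
Since $\#X\le n^K$, outside an event of probability $o(1)$ we have $\theta=T$ and $b_x(H_T)>0$ for all $x\in X$.

Second, $w(b_x(H_t))=0$ before time $t_x$, so
$$\mathbb E[S_t\mathbf 1_{t\le\theta}]\le\Gamma\chi(2)\,\mathbb E\sum_{x:\,t_x\le t}e^{(t-t_x)/4}\le C\rho^ne^{t/2}.$$
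The last step uses (11) and $e^{(t-t_x)/4}=1+\frac14\int_{t_x}^te^{(t-r)/4}dr$. Integration gives $\mathbb E\int_0^\theta S_t\,dt\le C\delta n^2$. By Markov's inequality, the integral exceeds $C_0\delta n^2$ with probability at most $\frac14$.

It remains to treat lattice vectors with $|x|>R$. If $|x|\le2$ and $\sigma=n\log|x|$, then $b_x(0)\ge\frac n2(1-e^{-2\sigma/n})\ge\sigma/2$. By (1) and (10), the expected number of such $x$ with $b_x(H_T)\le0$ is at most
$$\int_{K\ell}^\infty e^{\sigma-\sigma^2/(160\ell)}\,d\sigma\le n^{-K}.$$
If $|x|>2$, then $\langle Ax,x\rangle>2>\rho^2$ on the event of Lemma 5. ∎

## 5. The diffusion produces a covering

**Proposition 7.** Let $0<\varepsilon<\frac1{20}$ and $M=(\frac12+10\varepsilon)n\ell$. There is $\eta\in(0,1]$, depending only on $\varepsilon$, with the following property. For either process, with probability $1-o(1)$ uniformly over good $L$, the conditions
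$$\int_0^TS_t\,dt\le\eta n^2,\qquad\|A-I\|_{\rm op}\le\tfrac12$$
imply $\mu(A^{1/2}L)^n\le(1+o(1))Me^{-T/2}$.

**Proof.** Fix a good $L$ and a relevant $z$, and take the vectors $y_j$ of Proposition 4. Write $U_j=U_{y_j}$ and $N=M/\nu_z$, so that $n\ell/4\le N\le n\ell$. Put
$$\xi_j(t)=\log(j/N)+T/2+\langle H_t,U_j\rangle.$$
Steps 1–3 prove that
$$\mathbb P\Big(\int_0^TS_t\,dt\le\eta n^2\ \text{ and }\ \#\{j:\xi_j(T)<0\}<n\Big)\le2e^{-(1-4\varepsilon)N}. \tag{12}$$

*Step 1: two products and their initial values.* Let $q(s)=1/(1+e^{2s})$. Fix a smooth nonincreasing function $f$ that equals $1-\varepsilon$ on $(-\infty,-\varepsilon]$ and vanishes on $[0,\infty)$. For a bounded function $h$, let $h_t(s)=\mathbb E\,h(s+g_{T-t})$.

For $h=q$ and $h=-f$ we have
$$\partial_th_t+\tfrac12h_t''=0,\qquad 1+h_t\ge\varepsilon,\qquad |h_t'|+|h_t''|\le C_\varepsilon q_t. \tag{13}$$
The inequalities hold at $t=T$ and are preserved by Gaussian convolution. Define
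$$\Psi^h_t=\prod_{j\in J}\big(1+h_t(\xi_j(t))\big),\qquad Q_t=\sum_{j\in J}q_t(\xi_j(t)).$$

For any interval $\mathcal I$, completing the square gives
$$e^{-T/2}\int_{\mathcal I}e^sh_0(s)\,ds=\int_{\mathbb R}e^rh(r)\,\mathbb P(r+T+g_T\in\mathcal I)\,dr.$$
The functions $q_0$ and $f_0$ are nonincreasing, so we can compare sums over $j$ with integrals and substitute $s=\log(j/N)+T/2$. The range $n^{10}\le j\le n^{12}$ becomes an interval containing $[T-\ell/2,T+\ell/2]$, while $g_T$ has standard deviation $O(\sqrt\ell)$. Now $\int e^rq(r)\,dr=\pi/2$ and $\int e^rf(r)\,dr\ge1-2\varepsilon$. Using dominated convergence for $f$, we get
$$Q_0\le\tfrac\pi2N,\qquad \sum_jf_0(\xi_j(0))\ge(1-2\varepsilon-o(1))N.$$
Consequently
$$\Psi_0^q\le e^{\pi N/2},\qquad \Psi_0^{-f}\le e^{-(1-2\varepsilon-o(1))N}. \tag{14}$$

*Step 2: the drift.* Fix $h\in\{q,-f\}$. Put $a_j=h_t'/(1+h_t)$ and $c_j=h_t''/(1+h_t)$, both evaluated at $\xi_j(t)$. Let $\Sigma_{jk}=\langle\Sigma(H_t)U_j,U_k\rangle$. By Itô's formula and (13), $\Psi_t^h$ has drift $\phi_t\Psi_t^h$, where
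$$2\phi_t=-\sum_j(1-\Sigma_{jj})c_j+\sum_{j\ne k}a_ja_k\Sigma_{jk}.$$
Since $\Sigma\preceq\mathrm{Id}$ and $|U_j|\le1$,
$$\sum_{j,k}a_ja_k\Sigma_{jk}\le\Big|\sum_ja_jU_j\Big|^2\le\sum_ja_j^2+\sum_{j\ne k}a_ja_k\langle U_j,U_k\rangle.$$
Therefore
$$2\phi_t\le\sum_j(1-\Sigma_{jj})(a_j^2+|c_j|)+\sum_{j\ne k}a_ja_k\langle U_j,U_k\rangle. \tag{15}$$

By (13), each of $|a_j|$, $a_j^2$ and $|c_j|$ is at most $C_\varepsilon q_t(\xi_j(t))$, after enlarging $C_\varepsilon$. By (9),
$$0\le1-\Sigma_{jj}\le\frac1n+\sum_{x\in X}w(b_x(H_t))\langle U_x,U_j\rangle^2.$$
Using (8), apply Proposition 4(iv) to the first sum in (15) and Proposition 4(iii) to the second. This gives
$$\phi_t\le C'_\varepsilon\Big(\frac{Q_t}n+\frac{(Q_t+n)(S_t+n)}{n^2}+\frac{(Q_t+n)^2}{n^{13/12}}\Big).$$
Hence there is $C_1=C_1(\varepsilon)\ge1$ such that
$$\phi_t\le C_1N\big(S_t/n^2+n^{-1/13}\big)\qquad\text{whenever }Q_t\le5N. \tag{16}$$

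*Step 3: the tail bound.* Put $\eta=\varepsilon/(4C_1)$. Let $\zeta$ be the first time $t$ at which $Q_t=5N$, or $\int_0^tS_r\,dr=2\eta n^2$, or $t=T$. By (16), $\int_0^\zeta\phi_t\,dt\le\varepsilon N$. The process $\Psi_t^h\exp(-\int_0^t\phi_r\,dr)$ is a positive local martingale, so
$$\mathbb E\,\Psi_\zeta^h\le e^{\varepsilon N}\Psi_0^h.$$

Take $h=q$. Since $1+s\ge2^s$ on $[0,1]$, we have $\Psi^q_\zeta\ge2^{Q_\zeta}$. By (14),
$$\mathbb P(Q_\zeta=5N)\le e^{(\varepsilon+\pi/2-5\log2)N}\le e^{-N}.$$

Take $h=-f$. If $\zeta=T$ and fewer than $n$ of the $\xi_j(T)$ are negative, then $\Psi_\zeta^{-f}\ge\varepsilon^n$. Since $n=o(N)$, this event has probability at most
$$\varepsilon^{-n}e^{-(1-3\varepsilon-o(1))N}\le e^{-(1-4\varepsilon)N}.$$
If $\int_0^TS_t\,dt\le\eta n^2$, then either $Q_\zeta=5N$ or $\zeta=T$. This proves (12).

*Step 4: covering all of space.* The exponent $(1-4\varepsilon)N$ exceeds $(\frac12+6\varepsilon)n\ell$ when $\nu_z=1$, and exceeds $n\ell/4$ when $\nu_z=2$. By (5), with probability $1-o(1)$ the event in (12) occurs for no relevant $z$. Assume this, together with the two conditions in the proposition.

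Since $\mu(L)\le2$, every point of $\mathbb R^n$ is congruent modulo $L$ to some $z'\in2B$. Choose $z\in Z$ with $|z'-z|\le\omega$. If $z$ is not relevant, then $A^{1/2}z'$ lies within $0.7$ of $A^{1/2}L$, and $0.7^n\le Me^{-T/2}$.

If $z$ is relevant, at least $n$ indices have $\xi_j(T)<0$. By Proposition 4(ii), one of them also satisfies
$$|\langle u_j,A(z'-z)\rangle|\le\frac{\ell^3}{\sqrt n}\cdot2\omega=\frac2{n\ell}.$$
For this index, (8), Proposition 4(i) and $\xi_j(T)<0$ give
$$\langle Ay_j,y_j\rangle^{n/2}\le|y_j|^ne^{\langle H_T,U_j\rangle}\le(1+3/\ell)Me^{-T/2}.$$
The vector $y'=y_j-(z'-z)$ lies in $L-z'$ and satisfies
$$\langle Ay',y'\rangle\le\langle Ay_j,y_j\rangle+O(1/(n\ell)).$$
Since $\langle Ay_j,y_j\rangle\ge\frac12$, we conclude that $\langle Ay',y'\rangle^{n/2}\le(1+O(1/\ell))Me^{-T/2}$. ∎

## 6. Free planes

We use two more known results.

**Thunder's formula** ([Th]; see also [SW]). Let $1\le j<n$. In a Haar-random lattice of determinant $1$, the expected number of primitive rank $j$ sublattices of determinant at most $t$ is $c_{n,j}t^n$, where
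$$c_{n,j}\le C^n\prod_{i=1}^j\frac{\kappa_{n-j+i}}{\kappa_i}.$$

**A covering radius bound.** Let $\Lambda$ be a lattice of rank $m$, and suppose that every nonzero sublattice $\Lambda'$ of its dual has $\det\Lambda'\ge t^{\operatorname{rank}\Lambda'}$. Then
$$\mu(\Lambda)\le C\sqrt m/t. \tag{17}$$
This is the Euclidean case of the covering bound of Letwin, Reis and Rothvoss [LRR]. It also follows, through the canonical filtration, from [RS, Theorem 6.7] and the slicing theorem [KL].

**Proposition 8.** With probability $1-o(1)$, for every $k\ge1$, every $k$-dimensional affine subspace is at distance at most $Cn^{-k/(2n)}$ from $L$.

**Proof.** We have $\kappa_{m+1}/\kappa_m=\int_{-1}^1(1-t^2)^{m/2}dt\le\sqrt{2\pi/m}$. Hence
$$c_{n,j}\le C^n\prod_{i=1}^j\prod_{r=1}^{n-j}\sqrt{\frac{2\pi}{i+r-1}}.$$
With $m=\max(j,n-j)$, the geometric mean of the numbers $i+r-1$ is at least $(m!)^{1/m}\ge n/(2e)$. Since $j(n-j)\ge n-1$, it follows that $c_{n,j}\le(C/n)^{j(n-j)/2}$.

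Let $L_1=\kappa_n^{-1/n}L$. Its dual $L_1^*$ is Haar-random of determinant $1$. For a small constant $c$, Thunder's formula with $t=(cn)^{j(n-j)/(2n)}$ gives an expectation of at most $2^{1-n}$. So with probability $1-o(1)$, for every $j<n$, each rank $j$ sublattice $\Lambda'\subset L_1^*$ satisfies
$$(\det\Lambda')^{1/j}\ge(cn)^{(n-j)/(2n)}.$$

Let $z+E$ be an affine subspace of dimension $k$. By Kronecker's theorem, the closure of $L_1+E$ is $L_1+F$, where $F\supset E$ is a subspace spanned by lattice vectors. If $F=\mathbb R^n$, the distance from $z+E$ to $L_1$ is zero.

Otherwise the distance is at most the covering radius of the lattice $P_{F^\perp}L_1$. Its dual is $L_1^*\cap F^\perp$, whose sublattices have rank $j\le n-k$. So (17) applies with $t=(cn)^{k/(2n)}$ and bounds the distance by $C\sqrt n\,n^{-k/(2n)}$. Rescaling by $\kappa_n^{1/n}\le C/\sqrt n$ completes the proof. ∎

## 7. Proofs of the theorems

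**Proof of Theorem 1.** Fix $0<\varepsilon<\frac1{20}$, take $\eta$ and $M$ from Proposition 7, and put $\delta=\eta/C_0$. With probability at least $\frac34-o(1)$, the conclusions of Lemmas 5 and 6 and Propositions 7 and 8 hold together. Fix such an outcome and let $\Lambda=A^{1/2}L$. Then
$$\lambda(\Lambda)^n\ge\delta n^2e^{-T/2},\qquad \mu(\Lambda)^n\le(1+o(1))Me^{-T/2},$$
and
$$e^{-T/2-o(1)}\le\frac{\det\Lambda}{\kappa_n}\le e^{-T/2+1+o(1)}.$$
Thus $\Delta(\Lambda)\ge\frac13\delta n^22^{-n}$ and $\Theta(\Lambda)\le(\frac12+11\varepsilon)n\ell$. Since $\varepsilon$ is arbitrary, this proves (a) and (b).

Since $\|A^{1/2}\|_{\rm op}\le2$, every $k$-dimensional affine subspace is at distance at most $2Cn^{-k/(2n)}$ from $\Lambda$. For a suitable absolute constant $C'$ and $k\ge C'n/\ell$, this distance is below $\frac14$. As $\lambda(\Lambda)\ge\rho>\frac12$, the subspace meets the interior of a ball of the packing. This proves (c). ∎

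**Proof of Theorem 3.** Use the free process. By Proposition 4, Lemma 5 and Proposition 7, with probability $1-o(1)$ the matrix $A$ is positive definite and $\Theta(A^{1/2}L)\le(\frac12+11\varepsilon)n\ell$.

Put $g=(\det A)^{-1/(2n)}A^{1/2}$ if $A$ is positive definite, and $g=I$ otherwise. Then $g\in\mathrm{SL}_n(\mathbb R)$ is independent of $L$, so $gL$ is Haar-random. Since $\Theta$ is invariant under scaling, the theorem follows. ∎

## References

[AGZ] E. B. Abuya, N. Gargava, Y. Zhao, *Stochastically evolving ellipsoids with symmetries*, arXiv:2606.05105.

[BGLPS] B. Bukh, J. Gao, X. Liu, O. Pikhurko, S. Sun, *Covering large-dimensional Euclidean spaces by random translates of a given convex body*, arXiv:2510.25685.

[Bu] G. J. Butler, *Simultaneous packing and covering in Euclidean space*, Proc. London Math. Soc. (3) 25 (1972), 721–735.

[Co] H. Cohn, *Packing, coding, and ground states*, arXiv:1603.05202.

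[CFR] H. S. M. Coxeter, L. Few, C. A. Rogers, *Covering space with equal spheres*, Mathematika 6 (1959).

[Du] I. Dumer, *Covering spheres with spheres*, Discrete Comput. Geom. 38 (2007).

[GLPS] J. Gao, X. Liu, O. Pikhurko, S. Sun, *New upper bound for lattice covering by spheres*, Mathematika 72 (2026), e70066.

[GGS] N. Gargava, M. Gröbner, M. Simkin, *A cyclotomic gluing construction for lattice sphere packings*, arXiv:2610.12619.

[He] M. Henk, *Free planes in lattice sphere packings*, arXiv:math/0308098.

[HZZ] M. Henk, G. M. Ziegler, C. Zong, *On free planes in lattice ball packings*, Bull. London Math. Soc. 34 (2002), 284–290.

[KN] R. Kannan, H. Narayanan, *Random walks on polytopes and an affine interior point method for linear programming*, Math. Oper. Res. 37 (2012).

[Kl] B. Klartag, *Lattice packing of spheres in high dimensions using a stochastically evolving ellipsoid*, arXiv:2504.05042.

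[KL] B. Klartag, J. Lehec, *Affirmative resolution of Bourgain's slicing problem using Guan's bound*, Geom. Funct. Anal. 35 (2025).

[LRR] B. Letwin, V. Reis, T. Rothvoss, *Strongly log-concave measures and lattices*, arXiv:2610.29238.

[LL] H. Li, X. Liu, *Nearly sharp bounds for lattice coverings by convex bodies*, arXiv:2607.28429.

[OA] OpenAI, *A single-lattice covering bound of order $n\log n$*, preprint, September 2026, github.com/openai/math.

[ORW1] O. Ordentlich, O. Regev, B. Weiss, *New bounds on the density of lattice coverings*, J. Amer. Math. Soc. 35 (2022).

[ORW2] O. Ordentlich, O. Regev, B. Weiss, *Bounds on the density of smooth lattice coverings*, arXiv:2311.04644.

[RS] O. Regev, N. Stephens-Davidowitz, *A reverse Minkowski theorem*, arXiv:1611.05979.

[Ro1] C. A. Rogers, *A note on coverings and packings*, J. London Math. Soc. 25 (1950).

[Ro2] C. A. Rogers, *Mean values over the space of lattices*, Acta Math. 94 (1955).

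[Ro3] C. A. Rogers, *Lattice coverings of space*, Mathematika 6 (1959).

[SW] U. Shapira, B. Weiss, *A volume estimate for the set of stable lattices*, arXiv:1408.1248.

[Th] J. L. Thunder, *Higher-dimensional analogs of Hermite's constant*, Michigan Math. J. 45 (1998), 301–314.

[Zo] C. Zong, *From deep holes to free planes*, Bull. Amer. Math. Soc. 39 (2002), 533–555.
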